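\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand\bR{\mathbb{R}}
\newcommand\cP{\mathcal{P}}
\newcommand\cB{\mathcal{B}}
\newcommand\cN{\mathcal{N}}
\newcommand\cT{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Condensation for the Landau equation]{Centrifugal Condensation for the Landau Equation with Specular Reflection Boundary Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Landau equation with Coulomb interaction, specular reflection, and no force field forms singularities, in finite or infinite time, in certain unbounded real-analytic domains. This happens for an open set of data which contains arbitrarily small smooth functions. In a class of domains of revolution, every renormalized solution with nonzero angular momentum collapses locally onto a monokinetic ring, along a set of times of density one. Outside a compact bowl, the $L_\infty$ norm grows at least like $(\log t)^3$ along such a set, so that vacuum is unstable. Both results come from a description of the long-time behavior of large solutions which requires no a priori bounds. We also construct the renormalized solutions.
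\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

\subsection{Introduction}
Our subject is the Landau equation in an unbounded domain $\Omega\subset\bR^3$ with a reflecting wall:
\begin{equation}\label{landau}
\begin{aligned}
&\partial_t f+v\cdot\nabla_x f=\nabla_v\cdot\int_{\bR^3}\Phi(v-v_*)\big(f_*\nabla f-f\nabla f_*\big)\,dv_*,\\
&f(0,\cdot)=f_0,\qquad f(t,x,v)=f(t,x,R_xv),\quad x\in\partial\Omega.
\end{aligned}
\end{equation}
In these formulas $f_*=f(t,x,v_*)$, the unit normal $n=n_x$ points out of $\Omega$, and
$$
\Phi(z)=|z|^{-1}\big(I_3-|z|^{-2}z\otimes z\big),\qquad R_xv=v-2(v\cdot n)n .
$$

In bounded domains, solutions which start near a Maxwellian are global and bounded. See \cite{GHJO}, \cite{DGO}, the underlying linear theory of Dong, Guo, and Yastrzhembskiy \cite{DGY}, and the later works \cite{CM}, \cite{OW}. Spatially homogeneous solutions do not blow up \cite{GS}. In $\bR^3$, global solutions near vacuum were constructed in \cite{Luk} for moderately soft potentials, and in \cite{Li}, for a class of analytic data, for the Coulomb potential. For large data there are renormalized solutions \cite{V}, \cite{AV}. The theories of regularity and of convergence rates, for Eq. \eqref{landau} and for the Boltzmann equation, assume a priori bounds \cite{HS}, \cite{GHS}, \cite{DV05}. A central question is whether such bounds are true.

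Finite-time implosions have been constructed for very hard potentials $\gamma\in(\sqrt3,2]$ in \cite{BCG}; see \cite{JSW} for the Boltzmann equation. That mechanism is not available in the Coulomb case $\gamma=-3$ \cite{GHS}. Singular homoenergetic solutions, which have infinite mass, are given in \cite{CGN}. In these examples $f$ itself stays bounded.

We show that for Eq. \eqref{landau} the bounds cannot hold uniformly in time, by a stable mechanism which needs no symmetry of the data. We know of no earlier work proving that $f$ becomes unbounded for smooth, localized data in the Coulomb case.

The results are stated in Section \ref{s.main}, and the ideas are described in Section \ref{s.method}. The proofs occupy Sections \ref{s.budget}--\ref{s.proofs}. Appendix \ref{a.exist} contains the construction of solutions, and Appendix \ref{a.geom} two geometric lemmas.

\subsection{Notation}
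\begin{itemize}
\item \textit{Geometry.} We write $p=(t,x)$, $r=(x_1^2+x_2^2)^{1/2}$, and $\Omega_R=\Omega\cap B_R$. We fix a smooth radial function $\chi$ with $1_{B_1}\le\chi\le1_{B_2}$.
\item $Y=\partial_t+v\cdot\nabla_x$.
\item \textit{Collision quantities.} We set $\rho=\int f\,dv$, $A=\Phi*f$, $b=\nabla_v\cdot A$, and $W=A\nabla_vf-bf$. The right-hand side of \eqref{landau} is $\nabla_v\cdot W$, and $\nabla_v\cdot b=-8\pi f$. Further, $H(f)=\iint f\log f\,dxdv$ and
$$
D(t,x)=\frac12\iint ff_*\,\frac{|(v-v_*)\times(\nabla\log f-\nabla\log f_*)|^2}{|v-v_*|^3}\,dvdv_* .
$$
\item \textit{Data.} We always assume that
\begin{equation}\label{data}
f_0\ge0,\qquad 0<\iint f_0\,(1+|x|^2+|v|^2+|\log f_0|)\,dxdv<\infty,
\end{equation}
and we put $M=\iint f_0$, $E=\frac12\iint|v|^2f_0$, $J=\iint (e_3\times x)\cdot v\,f_0$.
\item A \textit{rotating Maxwellian} is a function
\begin{equation}\label{rot}
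\exp\big(\alpha+\Xi r^2-\beta|v-\omega\,e_3\times x|^2\big),\qquad \beta>0,\quad \Xi=\beta\omega^2 .
\end{equation}
\item A set $\cT\subset(0,\infty)$ has \textit{density one} if $|\cT\cap(0,T)|/T\to1$ as $T\to\infty$.
\item \textit{Constants.} The letters $N,c$ stand for positive constants whose values may vary. They may depend on $\Omega$ and $f_0$, but not on time.
\end{itemize}

\subsection{Main results}\label{s.main}
A \textit{test function} is a function $\phi\in C^2_0([0,\infty)\times\bR^6)$ with $\phi(t,x,v)=\phi(t,x,R_xv)$ on $\partial\Omega$. A vector field $X\in C^1(\overline\Omega)$ is \textit{monotone} if $X$ and $\nabla X$ are bounded, $v\cdot\nabla X\,v\ge0$ for all $v$, and $X\cdot n\le0$ on $\partial\Omega$.

\begin{definition}\label{d.sol}
A function $f\ge0$ is a \textit{renormalized solution} to Eq. \eqref{landau} if $\sqrt{f(t,x,\cdot)}\in H^1_{\rm loc}$ for a.e. $(t,x)$ and the following conditions hold.

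i) For a.e. $t$, we have $\iint f(t)=M$, $\iint|v|^2f(t)\le2E$, and
$$
\|x\sqrt{f(t)}\|_{L_2}\le\|x\sqrt{f_0}\|_{L_2}+t\sqrt{2E},\qquad H(f(t))+\int_0^t\!\!\int_\Omega D\le H(f_0).
$$

ii) For every monotone $X$ and a.e. $t$,
\begin{equation}\label{mom}
\iint f(t)\,X\cdot v\ge\iint f_0\,X\cdot v+\int_0^t\!\!\iint f\,v\cdot\nabla X\,v .
\end{equation}

iii) For every $\lambda>0$ and every test function $\phi\ge0$,
\begin{equation}\label{ren}
\iiint\Big(-\frac{f\,Y\phi}{1+\lambda f}+\frac{W\cdot\nabla_v\phi}{(1+\lambda f)^2}-\frac{2\lambda W\cdot\nabla_vf}{(1+\lambda f)^3}\,\phi\Big)\ge\iint\frac{f_0\,\phi(0)}{1+\lambda f_0}.
\end{equation}
\end{definition}

Condition iii) is the renormalized formulation with defect measure of \cite{V}. Its terms are integrable by Lemma \ref{l.point}. Any global classical solution which decays enough to justify the balance laws and the $H$-theorem satisfies i)--iii).

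\begin{theorem}[Existence]\label{t.exist}
Let $\Omega$ be a smooth domain and let $f_0$ satisfy \eqref{data}. Then Eq. \eqref{landau} has a renormalized solution.
\end{theorem}

\begin{assumption}\label{a.dom}
From now on, $\Omega$ is of one of the following two types.

\textit{Horn.} $\Omega=\{x_3>0,\ r^2<g(x_3)\}$. Here $g$ is real-analytic on $[0,\infty)$, positive on $(0,\infty)$, and has exactly one critical point. Moreover, $g(0)=0<g'(0)$, and as $z\to\infty$,
$$
g(z)\to0,\qquad \int_0^zg\to\infty,\qquad \log\int_0^zg=o(\log z).
$$

\textit{Exterior domain.} $\Omega$ is the exterior of a compact, connected, real-analytic surface other than a sphere. If it is a surface of revolution, its axis is the $x_3$-axis.
\end{assumption}

An example of a horn is $\{(x_1^2+x_2^2)(1+x_3^2)<x_3\}$.

In a domain of revolution, an \textit{equator} is a parallel circle $\Gamma_i\subset\partial\Omega$ at which $r|_{\overline\Omega}$ has a local maximum. Near $\Gamma_i$ we have $\Omega=\{r<\varrho(x_3)\}$, where $\varrho$ has a strict maximum at some $z_i$. The equator is \textit{nondegenerate} if $\varrho''(z_i)<0$. There are finitely many equators, and a horn has exactly one. We fix a small $\eta_0>0$ and set
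$$
\cN_i=\{|x_3-z_i|<\eta_0,\ 0<\varrho(x_3)-r<\eta_0\}.
$$
Domains without rotational symmetry have no equators.

\subsubsection{Horns}

\begin{theorem}[Collapse onto a ring]\label{t.horn}
Let
\begin{itemize}
\item[--] $\Omega$ be a horn whose equator $\Gamma$ has radius $r_*$,
\item[--] $f$ be any renormalized solution with $J\ne0$.
\end{itemize}
Then there are a set $\cT$ of density one and numbers $m(t)\in[J^2/(2Er_*^2),M]$ such that, for every compactly supported continuous $\phi$ on $\bR^6$,
$$
\iint f(t)\phi\,dxdv-\frac{m(t)}{2\pi r_*}\int_\Gamma\phi\Big(x,\frac{J\,e_3\times x}{m(t)r_*^2}\Big)\,ds(x)\longrightarrow0\qquad\text{as }t\to\infty\text{ in }\cT .
$$
\end{theorem}

\subsubsection{Exterior domains}
An exterior domain of revolution is the \textit{exterior of a bowl with aperture $a$} if
\begin{itemize}
\item[--] $\Omega\setminus\overline{B_a}$ consists of a bounded component $\Omega_{\rm in}$ and an unbounded component $\Omega_{\rm out}$,
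\item[--] $x\cdot n\le0$ on $\partial\Omega\cap\partial\Omega_{\rm out}$,
\item[--] $r_*:=\sup_{\Omega_{\rm in}}r>a$.
\end{itemize}
For example, invert the spheroid $\{(y_1^2+y_2^2)/100+(y_3-1)^2/\varepsilon^2\le1\}$ in the unit sphere. For small $\varepsilon$ one obtains a thin, nearly spherical bowl with $a=1/5$ and $r_*$ close to $1/2$. It has one equator of radius at least $a$, and this equator is nondegenerate.

Define $X_a=e_3\times x$ in $\Omega\setminus\Omega_{\rm out}$, and
$$
X_a=\frac{a^2}{|x|^2}\,e_3\times x+a\Big(1-\frac{a^2}{|x|^2}\Big)^{1/2}\frac{x}{|x|}\quad\text{in }\Omega_{\rm out}.
$$
Set $J_a=\iint f_0\,X_a\cdot v$. For data supported in $\Omega_{\rm in}\times\bR^3$, we have $J_a=J$.

\begin{theorem}[Condensation in a bowl]\label{t.bowl}
Let
\begin{itemize}
\item[--] $\Omega$ be the exterior of a bowl with aperture $a$,
\item[--] $f$ be any renormalized solution with $J_a>a\sqrt{2ME}$.
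\end{itemize}
Then the following assertions hold.

$(i)$ For a.e. $t$, the mass in $\Omega_{\rm in}\cap\{r>a\}$ is at least
$$
m_*:=\frac{J_a^2-2MEa^2}{2E(r_*^2-a^2)}>0 .
$$

$(ii)$ Along a set of times of density one,
$$
\iint_{\Omega_{\rm in}\times\bR^3}\min(f(t),1)\to0,\qquad \iint_{\Omega_{\rm in}\times\bR^3}f(t)\log f(t)\to\infty .
$$

$(iii)$ If all equators of radius at least $a$ are nondegenerate, then there is $c>0$ such that, on a set of times of density one,
$$
\|f(t)\|_{L_\infty}\ge c\,(\log t)^3 .
$$
\end{theorem}

The conditions $J\neq0$ and $J_a>a\sqrt{2ME}$ are open in $L_1((1+|v|^2)dxdv)$. They hold for suitable $f_0\in C_0^\infty$ and are invariant under $f_0\mapsto\varepsilon f_0$. Hence the two theorems give the following.

\begin{corollary}[Blow-up and instability of vacuum]
Let $\Omega$ and $f_0$ be as in Theorem \ref{t.horn} or \ref{t.bowl}, and let $\varepsilon>0$. For every renormalized solution with datum $\varepsilon f_0$, the quantities $\|f(t)\|_{L_q}$, $q>1$, and $\sup_x\int f\log f\,dv$ are unbounded in time. In particular, a classical solution with this datum blows up in finite or infinite time.
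\end{corollary}

Our last theorem shows that, outside an arbitrary analytic obstacle, rings are the only structures of subpolynomial height that retain mass.

\begin{theorem}[Resolution into rings]\label{t.res}
Let
\begin{itemize}
\item[--] $\Omega$ be an exterior domain and $f$ be any renormalized solution,
\item[--] $\Lambda(t)\uparrow\infty$ satisfy $\log\Lambda(t)=o(\log t)$, and $R>0$.
\end{itemize}
Then there are functions $F(t)=\sum_i1_{\cN_i}F_i(t)$ of mass at most $M+1$, each $F_i(t)$ being zero or a rotating Maxwellian with $\Xi\ge\log\Lambda(t)$, such that
$$
\|\min(f(t),\Lambda(t))-\min(F(t),\Lambda(t))\|_{L_1(\Omega_R\times\bR^3)}\to0
$$
along a set of times of density one. If $\Omega$ has no equator, then $F=0$.
\end{theorem}

\begin{remark}
Suppose that $\|f(t)\|_{L_\infty}\le t^{o(1)}$. By Theorem \ref{t.res}, along a set of times of density one, all mass that stays near the obstacle concentrates on the equators. If the obstacle has no rotational symmetry, the local mass therefore tends to zero, even when the billiard flow traps a set of positive measure.
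\end{remark}

\begin{remark}
The growth is caused by collisions, since free transport preserves all $L_q$ norms. Both the wall and the unboundedness of $\Omega$ are needed for this kind of concentration: in a bounded domain and in $\bR^3$, the estimates of \cite{DL} bound $\iint f|\log f|$ uniformly in time. We do not decide whether the blow-up time is finite, and we prove no upper bound matching $(\log t)^3$.
\end{remark}

\section{Method of the proof}\label{s.method}
\begin{enumerate}
\item \textbf{Trapping.} Gas can leave only near the axis, where it carries little angular momentum. Hence a fixed amount of it stays. For the bowl we express this by the field $X_a$, which joins a rotation to a multiplier of Morawetz type (cf. \cite{LP}). Since $|\Omega|=\infty$, there is no equilibrium of finite mass, so the trapped gas keeps evaporating and cools down. Confinement by angular momentum \cite{ON} and evaporative cooling \cite{Hess} are familiar in physics, where the trap is an external field.

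\item \textbf{Approximate equations.} The entropy produced up to time $T$ is $O(\log T)$. Therefore, on most time windows, $f/(1+f)$ is freely transported and $f$ is a local Maxwellian, up to errors $T^{-c}$. We use the symmetrization of the entropy dissipation from \cite{DV00}.

\item \textbf{Rigidity.} Exact local Maxwellian solutions were classified in \cite{D90}. The quantitative theory of \cite{DV05} assumes uniform smoothness and positivity. Compactness arguments do not see a solution whose limit is a singular measure. We prove instead a stability theorem with polynomial constants, which allows vacuum and needs no regularity. Let $v(p,p')=(x-x')/(t-t')$. The key observation is that
$$
(t-t')^2\log f(p,v(p,p'))
$$
is nearly quadratic in $p'$, because $f(p,\cdot)$ is nearly Maxwellian. By free transport it is nearly symmetric in $(p,p')$. It is therefore close to a polynomial in both variables.

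\item \textbf{Geometry.} The boundary condition forces the resulting exponent to be that of a rotating Maxwellian. Its tail outside the bowl is of relative size $e^{-N\Xi}$ and must be at most $T^{-c}$. Thus $\Xi\ge c\log T$, and the trapped mass occupies a phase volume of order $\Xi^{-3}$.
\end{enumerate}

\section{Entropy production and trapping}\label{s.budget}
In Sections \ref{s.budget}--\ref{s.proofs}, $f$ is a fixed renormalized solution. Set $V(t)=2+\int_\Omega e^{-|x|/t}dx$. For $t\ge1$ we have $V(t)\le Nt^3$. In a horn, $\log V(t)=o(\log t)$.

\begin{lemma}\label{l.budget}
$(i)$ For a.e. $t\ge2$,
$$
\iint f(t)\log_+f(t)+\int_0^t\!\!\int_\Omega D\le M\log V(t)+N\le N\log t .
$$

$(ii)$ In a horn, $\iint f(t)\,(e_3\times x)\cdot v=J$ for a.e. $t$.

$(iii)$ In an exterior domain, there are $R_1>0$ and a continuous function $\mathsf w(x)\ge0$, positive for $|x|>R_1$, such that $\int_0^\infty\iint\mathsf w|v|^2f<\infty$.
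\end{lemma}

\begin{proof}
For $(i)$, use the inequality $f\log_-f\le fy+e^{-y}$ with $y=\log V(t)+|x|/t+|v|^2$, together with Definition \ref{d.sol} i). For $(ii)$, take $X=\pm e_3\times x$ in \eqref{mom}.

For $(iii)$, let $\partial\Omega\subset B_{R_1}$ and $X=\psi(|x|)x/|x|$. Here $\psi$ is smooth and vanishes on $[0,R_1]$, $\psi'>0$ on $(R_1,\infty)$, and $\psi,\psi'$ are bounded. Then \eqref{mom} gives the claim with $\mathsf w=\min(\psi',\psi/|x|)$.
\end{proof}

In a horn we set $\mathsf w=0$.

\begin{proof}[Proof of Theorem \ref{t.bowl} $(i)$]
Let $s=|x|$. Consider a field $X$ equal to $e_3\times x$ off $\Omega_{\rm out}$, and to $\theta(s)\,e_3\times x+\psi(s)x/s$ in $\Omega_{\rm out}$, where $\psi\ge0$. On the boundary, $X\cdot n\le0$. Splitting $v$ into its radial and tangential parts, we have in $\Omega_{\rm out}$
$$
v\cdot\nabla X\,v\ge\psi'v_{\rm rad}^2+\frac\psi s|v_{\rm tan}|^2-s|\theta'|\,|v_{\rm rad}|\,|v_{\rm tan}| .
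$$
This is nonnegative if $(\psi^2)'=s^3(\theta')^2/2$.

Define $\psi$ by this equation and $\psi(a)=0$, with
$$
\theta(a)=1,\qquad \theta'=-2c_\varepsilon a^2s^{-3}\min\big(1,(s-a)/\varepsilon\big).
$$
The constant $c_\varepsilon\to1$ is chosen so that $\theta(\infty)=0$. The resulting fields are monotone and converge boundedly to $X_a$ as $\varepsilon\to0$. By \eqref{mom} and the Cauchy--Schwarz inequality,
$$
J_a^2\le\Big(\iint f(t)\,X_a\cdot v\Big)^2\le2E\int_\Omega\rho\,|X_a|^2\,dx .
$$
We have $|X_a|\le r_*$ in $\Omega_{\rm in}\cap\{r>a\}$ and $|X_a|\le a$ elsewhere. The assertion follows.
\end{proof}

\section{Approximate equations at late times}\label{s.approx}
Denote $\sigma(s)=e^s/(1+e^s)$, $\sigma(-\infty)=0$, and
$$
h=\frac f{1+f}=\sigma(\log f),\qquad G=\frac W{(1+f)^2},\qquad S=\frac{2W\cdot\nabla_vf}{(1+f)^3}.
$$

\subsection{Consequences of the entropy dissipation}
In this subsection $(t,x)$ is fixed, $L\ge1$, and the constants are absolute.

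Suppose that $0\le w\le1_{B_{2L}}$ and $\int w=m$. At most half of the mass of $w$ lies within distance $(m/(8\pi L))^{1/2}$ of a given line. Hence
\begin{equation}\label{cyl}
\int w_*\,|(v-v_*)\times e|^2\,dv_*\ge\frac{m^2|e|^2}{16\pi L},\qquad v,e\in\bR^3 .
\end{equation}

\begin{lemma}\label{l.point}
One has
\begin{gather}
\int_{B_L}(|G|+|S|)\,dv\le NL\,D^{1/2}(D+\rho)^{1/2},\label{GS}\\
\int_{B_L}|h(v+z)-h(v)|\,dv\le NL^2|z|^{1/2}(D+\rho)^{1/4},\qquad|z|\le1.\label{mod}
\end{gather}
\end{lemma}

\begin{proof}
We have $W=\int ff_*\Phi(\nabla\log f-\nabla\log f_*)\,dv_*$. By the Cauchy--Schwarz inequality, $|W\cdot e|^2\le f\,(Ae\cdot e)\,d(v)$ for all vectors $e$, where $\int d\,dv=2D$. With $I=A\nabla f\cdot\nabla f/(1+f)^3$, this gives
$$
|G|\le(|A|d)^{1/2},\qquad|S|\le2(Id)^{1/2}.
$$
Moreover, $\int_{B_{2L}}|A|\le NL^2\rho$ and $\int_{B_{2L}}|b|\le NL\rho$.

Multiply the identity $S=2I-b\cdot\nabla(h^2)$ by $\chi_L=\chi(\cdot/L)$ and integrate by parts:
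$$
2\int\chi_LI=\int\chi_LS+8\pi\int\chi_Lfh^2-\int h^2b\cdot\nabla\chi_L\le N\Big(D\int\chi_LI\Big)^{1/2}+N\rho .
$$
Thus $\int I\le N(D+\rho)$, and \eqref{GS} follows.

Let $m=\int_{B_{2L}}h$. By \eqref{cyl}, $A\ge cm^2L^{-4}I_3$ on $B_{2L}$. Therefore
$$
m\|\nabla h\|_{L_1(B_{2L})}\le NL^{7/2}(D+\rho)^{1/2}.
$$
The left-hand side of \eqref{mod} is at most $2m$, and also at most $|z|\,\|\nabla h\|_{L_1(B_{2L})}$. The geometric mean of these two bounds gives \eqref{mod}.
\end{proof}

By an \textit{exponent} we mean a function $q(v)=\alpha+\xi\cdot v-\beta|v|^2$ with $\beta>0$, or $q\equiv-\infty$.

\begin{lemma}\label{l.max}
For every $\kappa\in(0,1)$ there is an exponent $q$ such that
$$
\int_{B_L}|h-\sigma(q)|\,dv\le N\Big(\kappa L^3+\kappa^{-3}L^6D^{1/2}+\int_{|v|>L}f\,dv\Big).
$$
\end{lemma}

\begin{proof}
Let $w=\chi_Lh$, $m=\int w$, and $\mathcal A=B_L\cap\{f>\kappa\}$. Fix a large absolute constant $N_0$. If $|\mathcal A|<\kappa$ or $m\le N_0\int_{|v|>L}f$, we take $q=-\infty$. Assume that neither holds. Then $m\ge\kappa^2/2$.

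\textbf{Step 1: the gradient.} Choose $q^0=\xi\cdot v-\beta|v|^2$ so that $Z=\nabla\log f-\nabla q^0$ satisfies $\int wZ=0$ and $\int w\,v\cdot Z=0$. Let $\bar v=m^{-1}\int wv$. Since $h\nabla\log f=\nabla\log(1+f)$,
$$
2\beta\int w|v-\bar v|^2=\int\big(3\chi_L+(v-\bar v)\cdot\nabla\chi_L\big)\log(1+f)\ge3m-N\int_{|v|>L}f>0 .
$$
Hence $\beta>0$.

Put $z=v-v_*$ and $C=\int w\,v\otimes Z$, so that $\tr C=0$. Expanding the product, we get
$$
\iint ww_*\,(z\times Z)\cdot(z\times Z_*)=-2|C|^2+(\tr C)^2+\tr(C^2)\le0 .
$$
Also, $z\times(\nabla q^0-\nabla q^0_*)=0$. Together with \eqref{cyl}, this yields
$$
NL^3D\ge\iint ww_*|z\times(Z-Z_*)|^2\ge cm^2L^{-1}\int w|Z|^2 .
$$
Consequently,
\begin{equation}\label{Z}
\int_{B_L}h|Z|\le NL^2(D/m)^{1/2}\le N\kappa^{-1}L^2D^{1/2}.
\end{equation}

\textbf{Step 2: integration along segments.} Let $\psi=\log f-q^0$ and
$$
\Theta(v,v')=4\kappa^{-1}\int_{[v,v']}h|Z|\,ds .
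$$
We claim that for a.e. $(v,v')\in\mathcal A\times B_L$,
\begin{equation}\label{seg}
|h(v')-\sigma(q^0(v')+\psi(v))|\le\kappa+\Theta(v,v').
\end{equation}

Suppose first that $q^0(v')+\psi(v)\ge\log\kappa$. By concavity, $q^0+\psi(v)\ge\log\kappa$ on the whole segment. Therefore $h\ge\kappa/4$ along it, as long as $|\psi-\psi(v)|\le1$. This gives
\begin{equation}\label{psi}
\min(|\psi(v')-\psi(v)|,1)\le\Theta(v,v'),
\end{equation}
which implies \eqref{seg}.

Now suppose that $q^0(v')+\psi(v)<\log\kappa$. If $v'\notin\mathcal A$, both terms on the left of \eqref{seg} lie in $[0,\kappa]$. If $v'\in\mathcal A$, then $\psi(v')>\psi(v)$, so that $q^0(v)+\psi(v')\ge\log\kappa$. Exchanging $v$ and $v'$, we obtain \eqref{psi} again. This proves the claim.

Finally, $\iint_{B_L\times B_L}\Theta\le N\kappa^{-1}L^4\int_{B_L}h|Z|$. Since $|\mathcal A|\ge\kappa$, the estimates \eqref{Z} and \eqref{seg} prove the lemma with $q=q^0+\psi(v)$ for a suitable $v\in\mathcal A$.
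\end{proof}

\subsection{Approximate free transport}

\begin{lemma}\label{l.tr}
Let $u$ be a bounded function with bounded support on $(t_0,t_1)\times\bR^6$. Suppose that $Yu=\nabla_v\cdot G_0+\mu$, where $G_0\in L_1$ and $\mu$ is a finite measure, and that
$$
\|u(t,x,v+z)-u(t,x,v)\|_{L_1}\le B|z|^{1/2}\quad\text{for all }z .
$$
Then, for $s,\varepsilon\in(0,1)$,
\begin{multline*}
\int_{t_0+2s}^{t_1}\iint|u(t,x,v)-u(t-s,x-sv,v)|\\
\le N\big(\|\mu\|+\varepsilon^{-2}\|G_0\|_{L_1}+\varepsilon^{1/2}B+\varepsilon\|u\|_{L_1}\big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $U^\nu_\tau$ be the semigroup of the equation $Yu=\nu\Delta_vu$. For $\nu>0$ its kernel is $k=K(x-x'-\tau v',v-v')$, where $K$ is a fixed Gaussian rescaled by $(\nu\tau^3)^{1/2}$ in $x$ and by $(\nu\tau)^{1/2}$ in $v$. Hence $\|U^\nu_\tau\nabla_v\cdot G_0\|_{L_1}\le N(\nu\tau)^{-1/2}\|G_0\|_{L_1}$. Furthermore,
$$
U^\nu_\tau\Delta_vu(x,v)=\iint\Delta_{v'}k\;\big(u(x',v')-u(x',v)\big)\,dx'dv'.
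$$
Integrating first in $x$, we get $\|U^\nu_\tau\Delta_vu\|_{L_1}\le NB(\nu\tau)^{-3/4}$.

Duhamel's formula for $Yu-\nu\Delta_vu=\nabla_v\cdot G_0+\mu-\nu\Delta_vu$ now gives
\begin{equation}\label{duh}
\int_{t_0+s}^{t_1}\|u(t)-U^\nu_su(t-s)\|_{L_1}dt\le N\big(\|\mu\|+\nu^{-1/2}\|G_0\|_{L_1}+\nu^{1/4}B\big).
\end{equation}
Write $U'=U_s^{\varepsilon^4}$ and $U''=U_s^{\varepsilon^2}$. The Gaussian of $U'$ is narrower than that of $U''$ by the factor $\varepsilon$. Thus $(U'-U_s^0)U''$ has norm at most $N\varepsilon$ on $L_1$. It remains to apply \eqref{duh} to the two brackets in
\begin{align*}
u(t)-U^0_su(t-s)={}&[u(t)-U'u(t-s)]+(U'-U_s^0)[u(t-s)-U''u(t-2s)]\\
&+(U'-U^0_s)U''u(t-2s).\qedhere
\end{align*}
\end{proof}

\subsection{Good times}
For a large dyadic number $T$, set
$$
L=T^{1/100},\qquad\ell=L^{1/20},\qquad\delta=L^{-1/12},\qquad K=\Omega_{\log T}.
$$
A pair $(p,p')$ with $t\ne t'$ is \textit{admissible} if $|v(p,p')|\le L$ and the segment $[x,x']$ lies in $K^\circ=\{x\in K:\dist(x,\partial K)>1/L\}$.

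\begin{proposition}\label{p.good}
There is a measurable family of exponents $q_p$, $p\in[T/2,3T]\times K$, with the following property. Let
$$
\mathsf e(p)=\int_{B_L}|h(p,v)-\sigma(q_p(v))|\,dv .
$$
For all $t_0\in[T,2T]$ outside a set of measure $o(T)$, the interval $\mathcal I=(t_0-\ell,t_0+\ell)$ satisfies
\begin{gather}
\int_{\mathcal I\times K}\mathsf e\,dp+\int_{\mathcal I}\iint\mathsf w|v|^2f\le\delta^3,\label{g1}\\
\iint\big|\sigma\big(q_p(v(p,p'))\big)-\sigma\big(q_{p'}(v(p,p'))\big)\big|\,dpdp'\le\delta^3,\label{g2}\\
\Big|\iiint hY\phi\Big|\le\delta^3\big(\|\phi\|_{L_\infty}+\|\nabla_v\phi\|_{L_\infty}\big).\label{g3}
\end{gather}
The integral in \eqref{g2} is over the admissible pairs in $\mathcal I\times K$. In \eqref{g3}, $\phi$ is any test function supported in $\mathcal I\times\bR^3\times B_L$.
\end{proposition}

We call such times $t_0$ \textit{good}. They form a set of density one.

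\begin{proof}
\textbf{Step 1: the sources.} By \eqref{GS} and Lemma \ref{l.budget},
$$
\int_0^{8T}\!\!\int_\Omega\int_{B_{4L}}(|G|+|S|)\le NL(T\log T)^{1/2}.
$$
For test functions vanishing near $t=0$, let $\mathcal L(\phi)$ be the left-hand side of \eqref{ren} with $\lambda=1$. This functional is nonnegative. Hence
$$
\nu(\theta)=\lim_{R\to\infty}\mathcal L\big(\theta(t)\chi_{2L}(v)\chi(x/R)\big)=\iiint\big(-h\chi_{2L}\theta'+\theta\,G\cdot\nabla\chi_{2L}-\theta S\chi_{2L}\big)
$$
defines a measure on $(0,\infty)$. Since $\iint h\le M$, we have $\nu([T/4,4T])\le NL(T\log T)^{1/2}$.

By positivity,
\begin{equation}\label{nu}
|\mathcal L(\phi)|\le\nu(\mathcal I)\|\phi\|_{L_\infty}
\end{equation}
whenever $\mathcal I$ is an open interval and $\phi$ is supported in $\mathcal I\times\bR^3\times B_{2L}$. In particular, inside $\Omega$ we have $Yh=\nabla_v\cdot G+S+\mu$, where $\mu\geq 0$ and $\mu(\mathcal I\times\Omega\times B_{2L})\le\nu(\mathcal I)$.

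\textbf{Step 2: local Maxwellians.} Apply Lemma \ref{l.max} with $\kappa=L^{-4}$. To make $q_p$ measurable, choose it from a countable dense set of exponents. By Lemma \ref{l.budget} and the energy bound,
\begin{equation}\label{eint}
\int_{T/2}^{3T}\!\!\int_K\mathsf e\,dp\le NTL^{-1}\log^3T .
\end{equation}

\textbf{Step 3: transport.} Define
$$
\mathsf a(t,s)=\iint1_{\{|v|\le L,\ [x,x+sv]\subset K^\circ\}}\,|h(t+s,x+sv,v)-h(t,x,v)|\,dxdv .
$$
Take $\zeta\in C_0^\infty(K)$ with $|\nabla\zeta|\le NL$, equal to $1$ where $\dist(x,\partial K)\ge1/(2L)$ and to $0$ where $\dist(x,\partial K)\le1/(4L)$. Let $s_0=L^{-2}/100$ and $0<s\le s_0$. On each interval $(js_0,(j+3)s_0)\subset[T/4,4T]$ we apply Lemma \ref{l.tr}, with $\varepsilon=L^{-12}$, to
$$
u=h\,\zeta\big(x-(t-js_0)v\big)\chi_L(v).
$$
The cutoff is annihilated by $Y$, is supported in $\{x\in K\}$, and has $v$-gradient bounded by $N$. By \eqref{mod}, the constants $B$ of these intervals add up to at most $NL^2T\log^3T$. Hence the sum of the errors is at most
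$$
NL^{25}(T\log T)^{1/2}+NL^{-4}T\log^3T\le NL^{-4}T\log^3T .
$$
A flight of duration $|s|\le2\ell$ consists of at most $NL^3$ such short flights, and each of them preserves Lebesgue measure. Therefore
\begin{equation}\label{aint}
\int_{T/2}^{3T}\mathsf a(t,s)\,dt\le NTL^{-1}\log^3T,\qquad|s|\le2\ell .
\end{equation}

\textbf{Step 4: choice of $t_0$.} Consider the quantity
$$
\nu(\mathcal I)+\int_{\mathcal I}\Big(\int_K\mathsf e\,dx+\int_{-2\ell}^{2\ell}\mathsf a\,ds+\iint\mathsf w|v|^2f+\int_\Omega\int_{B_L}(|G|+|S|)\Big)dt .
$$
By Step 1, \eqref{eint}, \eqref{aint}, and Lemma \ref{l.budget} $(iii)$, its average over $t_0\in[T,2T]$ is at most $N\ell^2L^{-1}\log^3T$. Thus it is at most $L^{-1/2}$ outside a set of measure $o(T)$. For such $t_0$ we get \eqref{g1} and, by \eqref{nu}, also \eqref{g3}.

In the variables $p'=p+s(1,v)$ we have $dp'=|s|^3dvds$. By the triangle inequality, the integral in \eqref{g2} is then at most $N\ell^4L^{-1/2}\le\delta^3$.
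\end{proof}

\section{Rigidity of approximate Maxwellian flows}\label{s.rig}

\subsection{Conventions}
Fix good times $t_n\to\infty$ and numbers $\Lambda=\Lambda_n\to\infty$ with $\log\Lambda_n=o(\log t_n)$. We shift time so that $t_n=0$ and omit the index $n$. All statements are meant for large $n$.
\begin{itemize}
\item A quantity is \textit{moderate} if its modulus is at most $\Lambda^k$ for some fixed $k$. It is \textit{negligible} if it is $O(\Lambda^{-k})$ for every $k$. We write $\approx$ for equality up to a negligible error. For polynomials, these notions refer to the coefficients.
\item A set is \textit{thick} if its measure is at least $\Lambda^{-k}$ for some fixed $k$.
\end{itemize}
The numbers $\delta$, $1/\ell$, and $1/L$ are negligible. All points below have moderate $t$, and $x$ in a ball independent of $n$. Hence they lie in $\mathcal I\times K$.

We use the Remez inequality \cite{BG} in the following form. If $\Sigma\subset B_R$, $R\ge2$, and $|\Sigma|\ge1/R$, then the coefficients of a polynomial $Q$ are bounded by $R^N\sup_\Sigma|Q|$. Here $N$ depends only on the degree and the dimension.

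A point $p$ is \textit{typical} if $\mathsf e(p)\le\delta$ and the integral over $p'$ in \eqref{g2} is at most $\delta^2$. The remaining points have total measure at most $2\delta$. Let $p$ be typical. For all $p'$ with $(p,p')$ admissible, outside a set of measure $\delta$, we have with $v=v(p,p')$:
\begin{equation}\label{link}
\min(|q_p(v)|,|q_{p'}(v)|)\le k\log\Lambda\ \Longrightarrow\ |q_p(v)-q_{p'}(v)|\le\delta\Lambda^{k+1}.
\end{equation}

Let $\cP$ be the space of polynomials
$$
P(p,v)=\alpha(p)+\xi(p)\cdot v-\beta(p)|v|^2
$$
which have degree at most $2$ in $p$ and satisfy $YP=0$. Let $\cP_0$ be the subspace on which $\xi\cdot n=0$ on $\bR\times\partial\Omega$. It is described in Lemma \ref{l.jet}.

A moderate $P\in\cP$ \textit{governs} a set $\Sigma$ if $q_p\approx P(p,\cdot)$ uniformly over the typical $p\in\Sigma$. In that case, by \eqref{g1},
\begin{equation}\label{gov}
\int_\Sigma\int_{|v|\le\Lambda^k}|h-\sigma(P)|\,dvdp\approx0\quad\text{for every }k .
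\end{equation}

\subsection{Local rigidity and continuation}

\begin{lemma}\label{l.loc}
Let
\begin{itemize}
\item[--] $k\ge1$, $|t_0|,|v_0|\le\Lambda^k$, and $\dist(x_0,\partial\Omega)\ge\Lambda^{-k}$,
\item[--] $\cB$ be the ball of radius $\Lambda^{-6k}$ about $p_0$, and $\mathcal V$ the ball of radius $\Lambda^{-k}$ about $v_0$,
\item[--] $\Sigma\subset\cB$ be a thick set of typical points.
\end{itemize}

$(i)$ If $|q_p|\le k\log\Lambda$ on $\mathcal V$ for all $p\in\Sigma$, then some moderate $P\in\cP$ governs $\Sigma$. When $|\Sigma|\ge|\cB|/2$, the error is at most $\delta\Lambda^{N(k)}$.

$(ii)$ If a moderate $P\in\cP$ governs $\Sigma$ and $|P|\le k\log\Lambda$ on $\cB\times\mathcal V$, then $P$ governs $\cB$.
\end{lemma}

\begin{proof}
Let $\cB'=\cB+\Lambda^{-3k}(1,v_0)$. Every pair in $\cB\times\cB'$ is admissible and has $v(p,p')\in\mathcal V$. To $q_p=\alpha+\xi\cdot v-\beta|v|^2$ we associate the quadratic polynomial
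$$
Q_p(p')=(t-t')^2q_p(v(p,p'))=\alpha(t-t')^2+(t-t')\,\xi\cdot(x-x')-\beta|x-x'|^2 .
$$
For a quadratic polynomial $Q$ on $\bR^4$, let $\pi_pQ$ be the list consisting of its value, its gradient, and the traceless part of its $x$-Hessian at $p$. Then $Q$ has the displayed form if and only if $\pi_pQ=0$.

$(i)$ The space of quadratic polynomials on $\bR^4$ has dimension $15$. Choose $p_1,\dots,p_{15}\in\Sigma$ whose Vandermonde determinant has modulus at least half of its supremum. The corresponding Lagrange polynomials $l_i$ are bounded by $2$ on $\Sigma$. By the Remez inequality, the $l_i$ and the $Q_{p_i}$ are moderate. Define
$$
Q(p,p')=\sum_{i=1}^{15}l_i(p)\,Q_{p_i}(p').
$$

By \eqref{link}, we have $Q_{p'}(p_i)\approx Q_{p_i}(p')$ for all $i$ and all $p'\in\cB'$ outside a set of measure $15\delta$. For these $p'$, Lagrange interpolation gives $Q_{p'}\approx Q(\cdot,p')$.

Next fix $p\in\Sigma$. By \eqref{link} again, $Q_p(p')\approx Q_{p'}(p)\approx Q(p,p')$ for $p'\in\cB'$ outside a set of measure $16\delta$. By the Remez inequality, $Q_p\approx Q(p,\cdot)$.

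It follows that the polynomials $p\mapsto\pi_pQ(p,\cdot)$ and $p'\mapsto\pi_{p'}Q(\cdot,p')$ are negligible on thick sets, and hence negligible. They are obtained from $Q$ by a fixed linear map between finite-dimensional spaces. After a negligible change of $Q$, we may therefore assume that both vanish identically. Then
$$
Q(p,p')=(t-t')^2P(p,v(p,p'))=(t-t')^2P'(p',v(p,p')),
$$
where $P$ and $P'$ are of the form $\alpha+\xi\cdot v-\beta|v|^2$ with quadratic coefficients. Moving $p$ along a line through $p'$, we see that $YP=0$. Thus $P\in\cP$ governs $\Sigma$.

Each of these finitely many steps multiplies the error by a power of $\Lambda$ determined by $k$ and the thickness of $\Sigma$. This gives the error bound.

$(ii)$ Let $p'\in\cB'$ be typical. For $p\in\Sigma$ outside a set of measure $\delta$, and $v=v(p,p')$,
$$
q_{p'}(v)\approx q_p(v)\approx P(p,v)=P(p',v).
$$
Multiplying by $(t-t')^2$ and using the Remez inequality in $p$, we get $q_{p'}\approx P(p',\cdot)$. Hence $P$ governs $\cB'$. The same argument, from $\cB'$ back to $\cB$, finishes the proof.
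\end{proof}

Given $P$, we call a point $p$ \textit{$k$-charged} if $|t|\le\Lambda^k$, $x\in\Omega_k$, $\dist(x,\partial\Omega)\ge\Lambda^{-k}$, and $|P(p,v)|\le k\log\Lambda$ for some $|v|\le\Lambda^k$.

\begin{lemma}\label{l.chain}
Suppose that a moderate $P\in\cP$ governs a thick ball about $p_0$. Then, for each $k$, it governs the set of points joined to $p_0$ by a path of length at most $\Lambda^k$ which consists of $k$-charged points.
\end{lemma}

\begin{proof}
Choose $k_1>k+2$ so large that $P$ varies by at most $1$ within distance $2\Lambda^{-k_1}$ of any pair $(p,v)$ in the definition above. Cover the path by balls $\cB_0,\cB_1,\dots$ of radius $\Lambda^{-6k_1}$, centered on it, with consecutive centers at most half a radius apart. Their number is moderate.

Iterating Lemma \ref{l.loc} $(ii)$ alone would multiply the errors. We therefore restart with part $(i)$ on each ball. Both parts are used with $k_1$ in place of $k$.

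By $(ii)$, $P$ governs $\cB_0$. Then $(i)$ gives $P_0\in\cP$ which governs $\cB_0$ with error $\delta\Lambda^{N}$, and $P_0\approx P$ by the Remez inequality.

Suppose that $P_j$ governs $\cB_j$ with error $\delta\Lambda^N$ and that $|P_j-P_0|\le j\delta\Lambda^{N'}$. Then $P_j\approx P$ uniformly in $j$. By $(ii)$, applied to the typical points of $\cB_j\cap\cB_{j+1}$, the polynomial $P_j$ governs $\cB_{j+1}$, again uniformly in $j$. Hence the hypothesis of $(i)$ holds at all typical points of $\cB_{j+1}$. We obtain $P_{j+1}$ which governs $\cB_{j+1}$ with the same error $\delta\Lambda^N$.

The Remez inequality on $\cB_j\cap\cB_{j+1}$ gives $|P_{j+1}-P_j|\le\delta\Lambda^{N'}$, with $N'$ depending only on $k_1$. This closes the induction.
\end{proof}

\subsection{The boundary condition}
An exponent $q=\mathsf m-\beta|v-u|^2$ is \textit{$k$-regular} if $|\mathsf m|\le k\log\Lambda$ and $\beta,\beta^{-1},|u|\le\Lambda^k$.

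\begin{lemma}\label{l.wall}
Let $\Sigma\subset[0,1]\times\Omega_R$ be a thick set of typical points at which $q_p$ is $k$-regular. Then some moderate $P\in\cP_0$ governs a thick ball in $\bR\times\Omega$ centered at a point $p_0\in\Sigma$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a polynomial.} We discard a sufficiently thin boundary layer and use the pigeonhole principle in $p$ and $u$. This produces a thick subset of $\Sigma$ to which Lemma \ref{l.loc} $(i)$ applies, with a larger $k$. Let $P\in\cP$ govern this subset.

Use the pigeonhole principle again, at a scale on which $P$ varies by at most $1$. Lemma \ref{l.loc} $(ii)$ then shows that $P$ governs a thick ball about some $p_0\in\Sigma$. By regularity we can fix $v_0$ such that $|v_0|$ and $1/|v_0|$ are moderate and $P(p_0,v_0)=O(\log\Lambda)$.

\textbf{Step 2: reaching the wall.} The function $P(\cdot,v_0)$ is constant on the line $p_0+s(1,v_0)$. We consider the part of this line on which $x$ lies in a large fixed ball. Choose $\eta\le\Lambda^{-1}$, with $1/\eta$ moderate, so that $P(p,v)=O(\log\Lambda)$ whenever $p$ is within $\eta$ of this part and $|v-v_0|\le\eta$.

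We claim that the line comes within $\eta/10$ of $\partial\Omega$ inside the fixed ball. In a horn this is clear: follow the direction in which $x_3$ does not increase. Suppose it fails in an exterior domain. Then, by Lemma \ref{l.chain}, $P$ governs a thick ball on the line in the region $|x|>R_1+1$. By \eqref{gov}, $\int_{\mathcal I}\iint\mathsf w|v|^2f$ is not negligible, contrary to \eqref{g1}.

Follow the line until it first comes that close to the wall, and let $p_*\in\bR\times\partial\Omega$ be the nearest boundary point. By Lemma \ref{l.chain}, for each $j$, $P$ governs the points of $B_{\eta/2}(p_*)$ which lie in $\Omega$ at distance at least $\Lambda^{-j}$ from the wall. Since $j$ is arbitrary, \eqref{gov} holds on all of $B_{\eta/2}(p_*)\cap(\bR\times\Omega)$.

\textbf{Step 3: tangency.} Extend $n$ smoothly and take the test function
$$
\phi=\theta\,\xi(p)\cdot n_x,\qquad\theta=\chi\big(4(p-p_*)/\eta\big)\,\chi\big(v/(1+|v_0|)\big).
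$$
Its $C^1$ norm is moderate. By \eqref{g3} and \eqref{gov}, $\iiint\sigma(P)Y\phi\approx0$.

We integrate by parts, using $YP=0$, and symmetrize in $v\mapsto R_xv$. With $y=(\xi\cdot n)(v\cdot n)$ we have $P(p,R_xv)=P(p,v)-2y$. Therefore
$$
\int_{\bR\times\partial\Omega}\int\theta\,y\,\big(\sigma(P)-\sigma(P-2y)\big)\,dv\,dp\approx0 .
$$
The integrand is nonnegative. It is at least $\Lambda^{-N}y^2$ when $|p-p_*|\le\eta/4$ and $|v-v_0|\le\eta$. Hence the $L_2$ norm of $\xi\cdot n$ on this piece of the boundary is negligible. By Lemma \ref{l.jet}, $\dist(P,\cP_0)\approx0$. We replace $P$ by the nearest element of $\cP_0$.
\end{proof}

\subsection{The structure at good times}

\begin{proposition}\label{p.rig}
Along a subsequence, there are functions $F=F_n(x,v)$ such that, for all fixed $R$ and $k$,
\begin{equation}\label{close}
\int_0^1\!\!\int_{\Omega_R}\int_{\bR^3}|\min(f,\Lambda^k)-\min(F,\Lambda^k)|\,dvdxdt\approx0,
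\end{equation}
and one of the following alternatives holds.

$(a)$ $F=\sum_i1_{\cN_i}F_i$, and each $F_i$ is zero or a rotating Maxwellian with $\Xi/\log\Lambda\to\infty$.

$(b)$ $\Omega$ is a horn and $F$ is a rotating Maxwellian.

In both cases $\sup F$ and the parameters $\beta,\beta^{-1},\omega$ are moderate.
\end{proposition}

\begin{proof}
By a \textit{profile} we mean a moderate $P\in\cP_0$, defined along a subsequence, which governs a thick ball in $\bR\times\Omega$ about a typical point $p_0\in[0,1]\times\Omega_R$ with $k$-regular $q_{p_0}$, for some $R$ and $k$.

By Lemma \ref{l.jet}, $e^P$ is then of the form \eqref{rot} with moderate $\beta,\beta^{-1},\omega$. Without rotational symmetry, $\omega=0$. Put
$$
\mathsf m(x)=\max_vP=\alpha+\Xi r^2,
$$
so that $\mathsf m(x_0)=O(\log\Lambda)$.

The function $\min(f,\Lambda^k)$ is a Lipschitz function of $h$ with a moderate constant. Hence it suffices to prove that $h-F/(1+F)$ is negligible in $L_1([0,1]\times\Omega_R\times\bR^3)$. In doing so we may ignore the regions $|v|>\Lambda^j$ and $\dist(x,\partial\Omega)<\Lambda^{-j}$, with $j$ as large as we please. This follows from the energy bound, the inequality $h\le1$, and the Gaussian decay of $F$.

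\textbf{Step 1: warm profiles.} Suppose that some profile has $\Xi=O(\log\Lambda)$ along a subsequence. Then $\mathsf m=O(\log\Lambda)$ on bounded sets. Since $\Omega$ is connected, Lemma \ref{l.chain} shows that $P$ governs
$$
[0,1]\times\{x\in\Omega_R:\dist(x,\partial\Omega)\ge\Lambda^{-j}\}
$$
for all $R$ and $j$. In an exterior domain this contradicts \eqref{g1}. In a horn it gives $(b)$ with $F=e^P$.

From now on we assume that every profile has $\Xi/\log\Lambda\to\infty$.

\textbf{Step 2: cold profiles sit at equators.} Consider a path of bounded length which starts at $x_0$, stays at distance at least $\Lambda^{-N}$ from the wall, and along which $r$ does not decrease. We claim that $\mathsf m\le N'\log\Lambda$ on it.

Suppose that $\mathsf m$ reaches $j\log\Lambda$ at some point of the path. By Lemma \ref{l.chain} and \eqref{gov}, $f\ge c\Lambda^j$ on a subset of $[0,1]\times\Omega\times\bR^3$ of measure at least $\Lambda^{-N''}$. Here $N''$ depends only on $N$ and the bounds for $\beta$ and $\omega$, and not on $j$. For large $j$ this contradicts the mass bound, and the claim follows.

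By Lemma \ref{l.up}, $x_0$ must approach the union of the equators. Otherwise $\mathsf m$ could be increased by $c\,\Xi$ along such a path. Passing to a subsequence, $x_0$ approaches a single $\Gamma_i$. We then say that $P$ is a profile \textit{at} $\Gamma_i$.

\textbf{Step 3: one profile per equator.} In $\cN_i$ we use the coordinates $y=\varrho(x_3)-r$, $x_3$, and the angle. Let $j$ be large. From any point with $y\ge\Lambda^{-j}$, first move $x_3$ to $z_i$ with $y$ fixed, and then decrease $y$ to $\Lambda^{-j}$. Along this path $r$ does not decrease. It ends on a circle where $\mathsf m\ge\sup_{\cN_i}\mathsf m-1$.

Starting from $x_0$, we infer from Step 2 that $\sup_{\cN_i}\mathsf m=O(\log\Lambda)$. By joining two such paths along the circle and using Lemma \ref{l.chain}, we see that for every $j$,
\begin{equation}\label{top}
P\ \text{ governs }\ [0,1]\times\{x\in\cN_i:\ y\ge\Lambda^{-j},\ \mathsf m(x)\ge-j\log\Lambda\}.
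\end{equation}
For large $j$, the sets \eqref{top} of two profiles at $\Gamma_i$ have a thick intersection. Hence the two profiles differ negligibly.

Now treat the equators one after another. If there is a profile $P_i$ at $\Gamma_i$ along some subsequence, pass to that subsequence and put $F_i=e^{P_i}$. Otherwise put $F_i=0$. This defines $F$ as in $(a)$.

\textbf{Step 4: nothing else is left.} Suppose that $h-F/(1+F)$ is not negligible on $[0,1]\times\Omega_R\times\bR^3$. We use \eqref{g1} and discard the regions mentioned above, as well as the points where $\rho$ exceeds a large power of $\Lambda$. Along a subsequence we obtain a thick set of pairs $(p,v)$ on which $p$ is typical, the quantities $|v|$, $\rho(p)$, $1/\dist(x,\partial\Omega)$ are moderate, and
\begin{equation}\label{bad}
\big|\sigma(q_p(v))-F/(1+F)\big|\ge\Lambda^{-j}
\end{equation}
for some fixed $j$.

By \eqref{top}, $F<\Lambda^{-j}$ on this set. Hence $q_p(v)\ge-j\log\Lambda$ on it. By Fubini's theorem, there is a thick set $\Sigma$ of points $p$ whose $v$-slices are uniformly thick.

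We claim that $q_p=\mathsf m_p-\beta_p|v-u_p|^2$ is $k$-regular on $\Sigma$ for some $k$. For an integer $l$, the set $C_l=\{q_p\ge l\log\Lambda\}$ is either empty or a ball about $u_p$ of squared radius $(\mathsf m_p-l\log\Lambda)/\beta_p$. Since $\mathsf e(p)\le\delta$,
$$
|C_l\cap B_L|\le2\rho(p)\Lambda^{-l}+\text{a negligible term}.
$$
The balls $C_{-j}\subset C_{-j-1}$ contain a moderate velocity, and $1/L$ is negligible. Therefore their radii are moderate, and so are $u_p$ and $1/\beta_p$. Further, $C_{-j}$ is thick. For a large fixed $l$, the set $C_l$ thus has at most half its radius. This gives $\mathsf m_p=O(\log\Lambda)$, and then $\beta_p$ is moderate. The claim is proved.

By Lemma \ref{l.wall}, there is a profile $P$ with $p_0\in\Sigma$. By Steps 2 and 3, along a subsequence we have $x_0\in\cN_i$ and $q_{p_0}\approx P(p_0,\cdot)\approx P_i(p_0,\cdot)$ for some $i$. This contradicts \eqref{bad}.
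\end{proof}

\section{Proof of the main results}\label{s.proofs}
We use two elementary facts.

First, let $\Delta(t)\ge0$ be bounded and measurable. Suppose that every sequence of good times $t_n\to\infty$ has a subsequence along which $\int_{t_n}^{t_n+1}\Delta\to0$. Then $T^{-1}\int_0^T\Delta\to0$, and hence $\Delta\to0$ along a set of density one.

Second, the spatial density of \eqref{rot} is proportional to $e^{\Xi r^2}$. Restricted to $\cN_i$ and normalized, it converges to the uniform measure on $\Gamma_i$ as $\Xi\to\infty$. In a horn, the same is true on $\Omega_R$ for large $R$.

\begin{proof}[Proof of Theorem \ref{t.res}]
Let $\Delta(t)\le M$ be the infimum of the norm in the statement over all functions $F$ of the stated form. Apply Proposition \ref{p.rig} with $\Lambda_n=\Lambda(t_n+1)$. Alternative $(a)$ holds. Taking $R$ large and $\Lambda^k\ge\sup F$ in \eqref{close}, we see that $F$ has mass at most $M+o(1)$. Thus $F$ is allowed in the infimum for all $t\in[t_n,t_n+1]$, and \eqref{close} gives $\int_{t_n}^{t_n+1}\Delta\to0$.
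\end{proof}

\begin{proof}[Proof of Theorem \ref{t.horn}]
Let $\nu_\omega$ be the uniform probability measure on $\{(x,\omega\,e_3\times x):x\in\Gamma\}$. Fix a bounded metric for the vague topology on measures of mass at most $M$. Let $\Delta(t)$ be the distance from $f(t)\,dxdv$ to the compact set
$$
\{m\nu_\omega:\ J^2/(2Er_*^2)\le m\le M,\ \ m\omega r_*^2=J\}.
$$

Given good times $t_n\to\infty$, define $\Lambda_n$ by $(\log\Lambda_n)^2=\log V(t_n+1)\,\log t_n$. Then $\log\Lambda_n=o(\log t_n)$. By Lemma \ref{l.budget} $(i)$, the mass of $f(t)$ on $\{f>\Lambda_n\}$ tends to zero, uniformly for a.e. $t\in[t_n,t_n+1]$. Hence Proposition \ref{p.rig} gives, for every $R$,
\begin{equation}\label{L1}
\int_{t_n}^{t_n+1}\|f(t)-F_n\|_{L_1(\Omega_R\times\bR^3)}\,dt\to0 .
\end{equation}

By Lemma \ref{l.budget} $(ii)$, $J^2\le2E\int\rho\,r^2dx$. Since $r\to0$ at infinity in $\Omega$, the mass of $F_n$ in some fixed $\Omega_{R_0}$ is bounded below.

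We claim that $\Xi_n\to\infty$. In case $(a)$ this is known. In case $(b)$, suppose that $\Xi_n$ is bounded along a subsequence. Then the spatial density of $F_n$ is bounded below by a positive constant on all of $\Omega$. Since $|\Omega|=\infty$, this contradicts \eqref{L1} for large $R$.

At each $x$, at least half of the mass of $F_n$ has $|v|\ge|\omega_n|r$. By \eqref{L1} and the energy bound, $\omega_n$ is bounded. Therefore $\beta_n=\Xi_n/\omega_n^2\to\infty$. Along a subsequence, $F_n\to m\nu_\omega$ vaguely, with $0<m\le M$. By \eqref{L1} we may also assume that $f(t_n+s)\to m\nu_\omega$ for a.e. $s\in(0,1)$.

The contribution of the region $|x|+|v|>R$ to $\iint r|v|f$ tends to zero as $R\to\infty$, uniformly in time. Hence $m\omega r_*^2=J$. The energy bound gives $m\omega^2r_*^2\le2E$, that is, $m\ge J^2/(2Er_*^2)$. Thus $\int_{t_n}^{t_n+1}\Delta\to0$, and the theorem follows.
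\end{proof}

\begin{proof}[Proof of Theorem \ref{t.bowl} $(ii)$ and $(iii)$]
$(ii)$ Apply Theorem \ref{t.res} with $\Lambda(t)=\log(3+t)$. Along a set of density one, the integral of $\min(f,1)$ over $(\Omega_{\rm in}\setminus U)\times\bR^3$ tends to zero for every neighborhood $U$ of the equators. The integral over $U\times\bR^3$ is at most $N|U|R^3+2ER^{-2}$ for every $R$. This proves the first limit.

By $(i)$, for every $\lambda$ the mass in $\Omega_{\rm in}$ carried by $\{f>\lambda\}$ is then at least $m_*-o(1)$. Since $\iint_{\Omega_{\rm in}\times\bR^3}f\log_-f\le N$, the second limit follows.

$(iii)$ Suppose that the assertion is false. Then, for every $n$, the set
$$
\cT_n=\{t:\|f(t)\|_{L_\infty}\le n^{-1}(\log t)^3\}
$$
has positive upper density. We can therefore choose good times $t_n\to\infty$ with
$$
|\cT_n\cap[t_n,t_n+1]|\ge1/\log t_n,\qquad \Lambda_n:=\exp(n^{-1/4}\log t_n)\ge(\log t_n)^4 .
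$$

Apply Proposition \ref{p.rig}, with $R$ so large that $B_R\supset\overline{\Omega_{\rm in}}\cup\bigcup_i\cN_i$. By \eqref{close}, there is $s_n\in\cT_n\cap[t_n,t_n+1]$ at which $(i)$ and the energy bound hold, and
$$
\|f(s_n)-F\|_{L_1(\Omega_R\times\bR^3)}\approx0 .
$$
Since $F\ge\frac12\sup F$ on a thick set,
\begin{equation}\label{up}
\sup F\le Nn^{-1}(\log t_n)^3+1 .
\end{equation}

By $(i)$, some $1_{\cN_i}F_i$ has mass at least $c$, where $\Gamma_i$ has radius $r_i\ge a$. As in the previous proof, its parameter $\omega$ is bounded, so that $\beta\ge c\,\Xi$. By nondegeneracy,
$$
r_i^2-r^2\ge c\,\big(y+|x_3-z_i|^2\big)\quad\text{in }\cN_i .
$$
Integrating \eqref{rot}, we find
$$
c\le N\beta^{-3/2}\,\Xi^{-3/2}\sup F\le N\,\Xi^{-3}\sup F .
$$
Since $\Xi\ge\log\Lambda_n$, we get $\sup F\ge c\,n^{-3/4}(\log t_n)^3$. For large $n$ this contradicts \eqref{up}.
\end{proof}

\appendix
\section{Proof of Theorem \ref{t.exist}}\label{a.exist}
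We use a splitting scheme, as was done for the Boltzmann equation in \cite{DM}, and the following known results.
\begin{itemize}
\item[--] For a.e. initial point, the billiard flow in a smooth domain has finitely many reflections in bounded time, and it preserves Lebesgue measure \cite[Chapter 6]{CFS}. The statement is local, since the speed is conserved.
\item[--] For nonnegative data in $C_0^\infty(\bR^3)$, the homogeneous Landau equation has a global smooth solution with Gaussian decay \cite{GS}. It conserves mass, momentum, and energy, and satisfies the $H$-theorem.
\item[--] One has $\int|\nabla\sqrt f|^2(1+|v|)^{-3}dv\le N(1+D)$, where $N$ depends on upper bounds for the mass, energy, and entropy of $f(v)$, and on a lower bound for its mass \cite{D15}.
\item[--] Let $h^n$ be bounded in $L_\infty$ and $Yh^n=\nabla_v\cdot G^n+S^n$, with $G^n,S^n$ locally bounded sequences of measures. Then $\int h^n\psi(v)\,dv$ is precompact in $L_{1,\rm loc}$ for $\psi\in C_0^\infty$ \cite{DLM}, \cite{LPT}.
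\end{itemize}

\textbf{Step 1: the scheme.} Let $\tau=1/n$ and $g^0=f_0$. Given $g^j$, we perform three operations.
\begin{enumerate}
\item Transport $g^j$ by the billiard flow for time $\tau$. This defines $f^n$ on $[j\tau,(j+1)\tau)$.
\item Replace the final value by a finite sum $\sum_l1_{E_l}(x)\varphi_l(v)$, with disjoint bounded $E_l\subset\Omega$ and $0\le\varphi_l\in C_0^\infty$. We make an error of at most $2^{-j}\tau$ in $L_1((1+|x|^2+|v|^2)dxdv)$ and in $H$.
\item Evolve each $\varphi_l$ by the homogeneous equation for time $\tau$. This defines $\tilde f^n$ on the same interval, and its final value is $g^{j+1}$.
\end{enumerate}

Up to errors $o(1)$, both sequences satisfy the moment and entropy bounds of Definition \ref{d.sol} i), with $D$ computed from $\tilde f^n$ and integrated up to $t-\tau$. For monotone $X$, the jumps of $X\cdot v$ at reflections are nonnegative. Hence $f^n$ satisfies \eqref{mom} up to $o(1)$.

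Let $h^n=f^n/(1+f^n)$, and let $\tilde h^n,G^n,S^n$ be computed from $\tilde f^n$. By \eqref{GS}, $G^n$ and $S^n$ are bounded in $L_1$ on bounded sets. For every test function $\phi$,
\begin{equation}\label{split}
-\iiint h^nY\phi-\iint\frac{f_0\,\phi(0)}{1+f_0}=\iiint\big(S^n\phi-G^n\cdot\nabla_v\phi\big)+o(1).
\end{equation}
Indeed, $Yh^n$ consists of the jumps at the times $(j+1)\tau$. Up to the replacement errors, these jumps equal $\int_{j\tau}^{(j+1)\tau}(\nabla_v\cdot G^n+S^n)\,dt$. In particular, the velocity averages of $h^n$ are precompact.

\textbf{Step 2: strong compactness.} All norms in this step are taken on compact subsets of $(0,\infty)\times\Omega\times\bR^3$. During a collision step,
$$
\partial_t\tilde h=\nabla_v\cdot G+S,\qquad\partial_t\tilde h^2=\nabla_v\cdot(2\tilde hG)+S',\qquad|S'|\le3|S| .
$$
Let $u^n$ be the step function in time given by the initial values of $\tilde h^n$ in the collision steps, or the one given by the final values. Tested against a function which is Lipschitz in $v$, both $u^n-\tilde h^n$ and $(u^n)^2-(\tilde h^n)^2$ are $O(\tau)$. In the identity
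$$
|u^n-\tilde h^n|^2=(u^n)^2-(\tilde h^n)^2-2(u^n-\tilde h^n)\,\tilde h^n,
$$
we may mollify the last factor in $v$ at a uniformly small cost, by \eqref{mod}. Therefore $u^n-\tilde h^n\to0$ in $L_1$.

Let $u_0$ and $u_1$ be the step functions given by the initial and final values of $h^n$ in the transport steps. By what we just proved, both change by at most $N|z|^{1/2}+o(1)$ in $L_1$ under $v\mapsto v+z$. Since $u_1(x,v)=u_0(x-\tau v,v)$, the same is true of $u_0$ under $x\mapsto x+\tau z$. Consequently it is true, under $v\mapsto v+z$, of $h^n=u_0(x-sv,v)$, where $s=t-j\tau\in[0,\tau)$.

Together with the compactness of the averages, this shows that a subsequence of $h^n$ converges in $L_1$. The functions $u_1$ and $\tilde h^n$ have the same limit. By the moment and entropy bounds, $f^n$ and $\tilde f^n$ converge to the same function $f$ in $L_1((0,T)\times\Omega\times\bR^3)$ for every $T$.

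\textbf{Step 3: the limit.} By Fatou's lemma and the estimate of \cite{D15}, $\sqrt{f(t,x,\cdot)}\in H^1_{\rm loc}$ for a.e. $(t,x)$. Let $I$ be as in Lemma \ref{l.point}. Up to constants, the integrals of $D$ and of $\phi I$, for $\phi\ge0$, are the squared $L_2$ norms of
$$
\Phi^{1/2}(\nabla_v-\nabla_{v_*})\sqrt{ff_*}\qquad\text{and}\qquad\sqrt\phi\;\Phi^{1/2}\nabla_v\big((1+f)^{-1/2}\sqrt{f_*}\big).
$$
These expressions converge in distributions on $\{v\ne v_*\}$. Hence both integrals are lower semicontinuous. Conditions i) and ii) of Definition \ref{d.sol} now follow from Fatou's lemma.

Finally,
$$
G=\nabla_v\cdot(Ah)-b\Big(h+\frac f{(1+f)^2}\Big),\qquad S=2I-\nabla_v\cdot(bh^2)-8\pi fh^2,
$$
and $A$, $b$ converge in $L_1$ on bounded sets. Passing to the limit in \eqref{split} gives \eqref{ren} with $\lambda=1$. The same argument applied to $\lambda f^n$ and $\lambda\tilde f^n$ gives it for every $\lambda>0$. \qed

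\section{Two geometric lemmas}\label{a.geom}

\begin{lemma}\label{l.jet}
The space $\cP_0$ consists of the polynomials $\alpha+c_0(e_3\times x)\cdot v-\beta|v|^2$ with constants $\alpha,c_0,\beta$. Here $c_0=0$ if $\Omega$ has no rotational symmetry.

Moreover, for each $R$ there is $N$ such that, for $x_*\in\partial\Omega\cap B_R$, $t_*\in\bR$, $0<\eta<1/N$, and $P\in\cP$,
$$
\dist(P,\cP_0)\le(1+|t_*|)^2\,\eta^{-N}\,\|\xi\cdot n\|_{L_2((\bR\times\partial\Omega)\cap B_\eta(p_*))}.
$$
\end{lemma}

\begin{proof}
As in \cite{D90}, the equation $YP=0$ means that
$$
\nabla\beta=0,\qquad\nabla\xi+\nabla\xi^T=2\,\partial_t\beta\,I_3,\qquad\partial_t\xi+\nabla\alpha=0,\qquad\partial_t\alpha=0 .
$$
Thus, for each $t$, the field $\xi(t,\cdot)$ generates a group of similarities. If $P\in\cP_0$, this group preserves $\Omega$.

A compact obstacle and a horn have finite inradius, so the group consists of isometries. In a horn it fixes the tip and the axis. For an obstacle it fixes the centroid, and two independent rotations would make $\partial\Omega$ a sphere. Hence $\xi=c_0(t)\,e_3\times x$, with $c_0=0$ in the absence of symmetry. Since $e_3\times x$ is not a gradient, $c_0$, $\alpha$, and $\beta$ are constant.

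Next, fix $x_*$. Consider the subspace of those $P$ for which $\xi\cdot n$ vanishes to order $l$ at $(0,x_*)$ along $\bR\times\partial\Omega$. These subspaces decrease in $l$ and therefore stabilize. Since $\partial\Omega$ is analytic and connected, they stabilize at $\cP_0$. So, for some $l$, the $l$-jet of $\xi\cdot n$ defines a norm on $\cP/\cP_0$.

By continuity and compactness, $l$ and the constants of norm equivalence can be chosen uniformly for $x_*\in\partial\Omega\cap\overline{B_R}$. By Taylor's formula, the $L_2$ norm in the statement is at least
$$
(c\,\eta^{l+3/2}-N\eta^{l+5/2})\dist(P,\cP_0)
$$
when $t_*=0$. Translation in time fixes $\cP_0$ and has norm at most $N(1+|t_*|)^2$ on $\cP$. The estimate follows.
\end{proof}

\begin{lemma}\label{l.up}
Let $\Omega$ be a domain of revolution satisfying Assumption \ref{a.dom}, and let $C\subset\overline\Omega$ be a compact set disjoint from the equators. Then there is $c>0$ such that each $x\in C\cap\Omega$ is the starting point of a path in $\Omega$, of length at most $1$, along which
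\begin{itemize}
\item[--] $r$ does not decrease, and $r^2$ increases in total by at least $c$,
\item[--] the distance to $\partial\Omega$ is at least $c\dist(x,\partial\Omega)$.
\end{itemize}
\end{lemma}

\begin{proof}
By compactness, it suffices to consider $x$ near a given point $x_*\in C$. Let $e_r$ be the unit vector pointing away from the axis. On the axis, let it be any horizontal unit vector.

If $x_*\in\Omega$, move in the direction $e_r(x)$. If $x_*\in\partial\Omega$ and $n_{x_*}\ne e_r$, move in the direction $e_r(x)-n_{x_*}$. This increases both $r$ and the distance to the wall.

If $n_{x_*}=e_r$, then locally $\Omega=\{r<\varrho(x_3)\}$. The function $\varrho$ is analytic, and it is not constant because $\partial\Omega$ is not a cylinder. Since $x_*$ is not on an equator, $\varrho$ is either strictly monotone near $x_{*3}$ or has a strict minimum there. Move $x_3$ by a fixed small amount in a direction in which $\varrho$ increases, keeping $\varrho(x_3)-r$ constant.
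\end{proof}

\end{document}
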